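\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\newcommand{\Prob}[1]{\mathbb{P}\left\{#1\right\}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\ip}[2]{\langle #1,\,#2\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cnst}{\mathrm{C}}
\newcommand{\DFT}{\mathbf{F}}
\newcommand{\W}{\mathcal{W}}

\begin{document}

\title[Uniform Independence of Spikes and Sines]{On the Uniform Linear Independence of Spikes and Sines}
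\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Keep each of the $n$ spikes with probability $p<1$ and each of the $n$ sines with probability $q<1$. This paper shows that, with high probability, \emph{every} collection of $cn$ survivors is well conditioned. The squared norms of the corresponding Fourier submatrices are uniformly at most $\max\{p,q\}+\eps$, and this constant is sharp. As a consequence, the functions with support in one random set and spectrum in another form a Euclidean section of $\ell_1^n$ with constant distortion. Both statements fail when only one set is random. The proof depends on a multiscale regularity lemma for matrices with small entries.
\end{abstract}

\maketitle

\section{Introduction}

The dictionary of $n$ impulses and $n$ complex exponentials can contain a linearly dependent collection with only $2\sqrt n$ members \cite{DS89}. A guarantee that covers all sparse representations must therefore stop at this scale. Tropp \cite{Tro08} proved that a \emph{typical} collection is much better behaved: it remains well conditioned until its size reaches a constant proportion of $n$. That theorem is silent about a collection chosen by an adversary.

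This paper obtains the linear scale and the uniform guarantee at the same time. It is enough to discard a small random fraction of the spikes and a small random fraction of the sines. What remains is still almost twice overcomplete, and it has no ill-conditioned subcollection of small proportional size.

\subsection{Spikes and Sines}

We equip $\C^n$ with the inner product $\ip{x}{y}=y^*x$. The symbol $\norm{\cdot}$ denotes the $\ell_2$ norm of a vector and the spectral norm of a matrix, while $\norm{\cdot}_r$ is the $\ell_r$ norm. We write $x\circ y$ for the entrywise product, $\mathbf 1_S$ for the indicator of a set, and $x_S=\mathbf 1_S\circ x$. The letter $\cnst$ stands for a universal constant that may vary from line to line.

The discrete Fourier transform (DFT) is the unitary matrix $\DFT$ with entries $n^{-1/2}\mathrm{e}^{-2\pi\mathrm{i}jk/n}$. The \emph{spikes} are the columns of the identity, and the \emph{sines} are the columns of $\DFT^*$. For a matrix $A$, the submatrix with rows in $\Omega$ and columns in $T$ is $A_{\Omega T}$.

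Our upper bounds use only two features of the DFT. For $M\ge1$, we say that an $n\times n$ matrix $A$ is \emph{$M$-flat} when
$$
\norm{A}\le1\qquad\text{and}\qquad \abs{A_{jk}}\le Mn^{-1/2}\quad\text{for all $j,k$.}
$$
Fourier matrices of finite abelian groups and normalized Hadamard matrices are $1$-flat.

\subsection{Uniform Linear Independence}

Take the spikes indexed by $T$ and the sines indexed by $\Omega$. Their Gram matrix has extreme eigenvalues $1\pm\norm{\DFT_{\Omega T}}$, so this one norm decides both linear independence and conditioning.

A \emph{random set of density $p$} contains each index in $\{1,\dots,n\}$ independently with probability $p$. Suppose that we draw random sets $T_0$ and $\Omega_0$ of densities $p$ and $q$. When $p+q>1$, the resulting dictionary is overcomplete and $\norm{\DFT_{\Omega_0T_0}}=1$ with high probability. The quantity of interest is
$$
\max\bigl\{\norm{\DFT_{\Omega T}}:\ T\subset T_0,\ \Omega\subset\Omega_0,\ \abs{T}\le cn,\ \abs{\Omega}\le cn\bigr\}.
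$$
The sets $T$ and $\Omega$ may depend on $T_0$ and $\Omega_0$ in any way.

\subsection{Summary of Results}

We show that the square of this maximum tends to $\max\{p,q\}$ as $n\to\infty$ and then $c\to0$. If only one of $T$ and $\Omega$ is required to be small, the limit is $p+q-pq$. The second result implies that the kernel of a Fourier submatrix with random rows and random columns is a Kashin subspace. We also prove that random deletion produces uniform conditioning in every incoherent tight frame of bounded redundancy. The precise statements begin in Section~\ref{sec:both}.

\subsection{Outline}

Section~\ref{sec:history} reviews earlier bounds and states the new ones. Section~\ref{sec:proofs} establishes the upper bounds, and Section~\ref{sec:examples} gives matching examples. Open problems appear in Section~\ref{sec:future}. Appendix~\ref{app:band} contains the approximation argument behind the regularity lemma.

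\section{History and Results}\label{sec:history}

We sort the literature according to the number of sets that are random.

\subsection{Bounds for fixed sets}

Donoho and Stark \cite{DS89} proved that $\norm{\DFT_{\Omega T}}<1$ whenever $\abs{T}\abs{\Omega}<n$. If $n$ is a square, the multiples of $\sqrt n$ support a Dirac comb that equals its own transform, so their condition cannot be relaxed. The same scale governs uniform recovery by $\ell_1$ minimization \cite{EB02}.

For prime $n$, Tao \cite{Tao05} showed that any $n$ spikes and sines are independent. Conditioning is another matter. A long block of consecutive sines can synthesize a pulse with almost all of its energy in a short interval, and this is true for every $n$.

\subsection{Bounds when one set is random}

Cand\`es and Tao \cite{CT06} proved that a random set of rows of $\DFT$ acts almost isometrically on all sparse vectors. Their logarithmic factors were reduced in \cite{RV08,Bou14,HR17}. The recent bound of Burstein, Iosevich, and Krause \cite{BIK26a} requires on the order of $k\log(2k)\log(2\mathrm{e}n/k)$ rows for sparsity $k$, and it matches a lower bound for Walsh matrices in a range of parameters. With half of the rows, it reaches sparsity of order $n/(\log n\log\log n)$.

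A parallel line of work belongs to Banach space theory. Kashin \cite{Kas77} discovered that $\ell_1^n$ has subspaces of proportional dimension on which the normalized $\ell_1$ and $\ell_2$ norms agree up to a constant. It is natural to look for such a subspace among the spans of sets of characters. Bourgain and Talagrand \cite{Tal98} obtained the distortion $\cnst\sqrt{\log n\log\log n}$ in this way; see \cite{GMPT08,BIK26b} for extensions to arbitrary proportions.

Neither line can reach a constant. A random set of frequencies with fixed density contains arbitrarily long blocks as $n$ grows, and each block synthesizes a narrow pulse.

\subsection{Bounds when both sets are random}\label{sec:both}

The starting point for this paper is the following result.

\begin{thm}[Tropp {\cite[Thm.~9]{Tro08}}]\label{thm:tropp}
Fix $\eta>0$, and let $n$ be large. Draw $T$ and $\Omega$ independently and uniformly with prescribed cardinalities whose sum is at most $c(\eta)\,n$. Then $\norm{\DFT_{\Omega T}}^2<0.5$, except with probability $\exp\{-n^{1/2-\eta}\}$.
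\end{thm}

Farrell \cite{Far11} later identified the limiting singular value distribution of a random submatrix. Chen et al.\ \cite{CZJDL26} recently showed that $\ell_1$ minimization from random rows recovers all vectors on one random support of linear size. These theorems concern the random sets themselves. Our main result concerns all of their small subsets.

\begin{thm}\label{thm:main}
Fix $\eps>0$, $\eta\in(0,1/4]$, and $M\ge1$. There are numbers $c>0$ and $N$, depending only on these parameters, with the following property. Let $n\ge N$, and let $A$ be an $M$-flat $n\times n$ matrix. Let $T_0$ and $\Omega_0$ be random sets of densities $p$ and $q$, with any joint distribution. Except with probability $\exp\{-n^{1/2-\eta}\}$, all sets $T\subset T_0$ and $\Omega\subset\Omega_0$ satisfy
\begin{align}
\norm{A_{\Omega T}}^2&\le\max\{p,q\}+\eps&&\text{when $\max\{\abs{T},\abs{\Omega}\}\le cn$;}\label{eq:two}\\
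\norm{A_{\Omega T}}^2&\le p+q-pq+\eps&&\text{when $\min\{\abs{T},\abs{\Omega}\}\le cn$.}\label{eq:one}
\end{align}
\end{thm}

For example, discard one percent of the spikes and sines at random. About $1.98n$ atoms remain, and every $cn$ of them have a Gram matrix with condition number below $450$.

Neither constant in the theorem can be improved.

\begin{thm}\label{thm:sharp}
Fix $p,q\in(0,1]$ and $c,\eps>0$. Let $T_0$ and $\Omega_0$ be independent random sets of densities $p$ and $q$. With probability tending to one, there are sets $T,T'\subset T_0$ and $\Omega\subset\Omega_0$, each of cardinality at most $cn$, for which
$$
\norm{\DFT_{\Omega T}}^2\ge\max\{p,q\}-\eps\qquad\text{and}\qquad\norm{\DFT_{\Omega_0T'}}^2\ge p+q-pq-\eps.
$$
\end{thm}

The case $p=1$ confirms that both sets must be thinned. The exponent $1/2$ in the probability is also best possible: when $n$ is a square, the Dirac comb lies in both sets with probability $(pq)^{\sqrt n}$.

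\begin{rem}
A uniformly random set of cardinality at most $pn$ can be coupled to lie inside a random set of density $p+\eps$, except with probability $\mathrm{e}^{-2\eps^2n}$. Theorem~\ref{thm:main} therefore holds for sets of prescribed cardinality as well. Small densities give Theorem~\ref{thm:tropp}.
\end{rem}

\subsection{Euclidean sections}

The bound \eqref{eq:one} yields Kashin's theorem with a Fourier submatrix in place of a random rotation.

\begin{cor}\label{cor:kashin}
Fix $p,q\in(0,1)$, $\eta\in(0,1/4]$, and $M\ge1$. Let $U$ be an $M$-flat unitary matrix, let $T_0$ and $\Omega_0$ be random sets of densities $p$ and $q$, and put $R=\Omega_0^c$. There is a number $D=D(p,q,\eta,M)$ such that, for large $n$ and except with probability $\exp\{-n^{1/2-\eta}\}$,
\begin{equation}\label{eq:robust}
\norm{f}\le D\bigl(n^{-1/2}\norm{f}_1+\norm{(Uf)_R}\bigr)\qquad\text{whenever $\supp f\subset T_0$.}
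\end{equation}
In particular, the subspace $E=\{f:\supp f\subset T_0,\ \supp Uf\subset\Omega_0\}$ has dimension at least $\abs{T_0}+\abs{\Omega_0}-n$, and
$$
n^{-1/2}\norm{f}_1\le\norm{f}\le Dn^{-1/2}\norm{f}_1\qquad\text{for all $f\in E$.}
$$
The same inequalities hold for $Uf$ in place of $f\in E$.
\end{cor}

Taking $p$ and $q$ near one, we can make the codimension of $E$ any small proportion of $n$. The subspace is specified by $2n$ bits, and for $U=\DFT$ its defining equations can be evaluated with one fast Fourier transform.

Inequalities of this kind imply uniform sparse recovery by a standard argument \cite{KT07}. Suppose that $x$ is supported on $T_0$ and that we observe $(Ux)_R$ with an error of norm at most $\nu$. Let $\hat x$ have least $\ell_1$ norm among the vectors on $T_0$ that fit the data to this accuracy. For every set $S$ with $\abs{S}\le n/(16D^2)$,
\begin{equation}\label{eq:recovery}
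\norm{\hat x-x}\le4D\bigl(n^{-1/2}\norm{x_{S^c}}_1+\nu\bigr).
\end{equation}

\subsection{Tight frames}

Theorem~\ref{thm:main} allows $T_0=\Omega_0$, so it also applies to Gram matrices. Let $\Phi$ be an equiangular tight frame of redundancy two, such as the Paley frame \cite{BFMW13}. The matrix $\Phi^*\Phi-I$ is $\sqrt2$-flat. By \eqref{eq:two}, a random set of columns of density $p$ has the restricted isometry property of order $cn$ with constant $\sqrt{p+\eps}$. This subframe is overcomplete when $p>1/2$. The method covers any bounded redundancy.

\begin{thm}\label{thm:frames}
Fix $p,\lambda_0\in(0,1)$, $\eta\in(0,1/4]$, and $M\ge1$. There are numbers $c>0$ and $N$ with the following property. Let $n\ge N$ and $d\ge\lambda_0n$. Let $\Phi$ be a $d\times n$ matrix with $\Phi\Phi^*=(n/d)I$ whose columns are unit vectors with pairwise inner products of modulus at most $Mn^{-1/2}$. Let $S$ be a random set of density $p$. Except with probability $\exp\{-n^{1/2-\eta}\}$,
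$$
\tfrac1{16}\lambda_0^3(1-p)^2\norm{h}^2\le\norm{\Phi h}^2\le\lambda_0^{-1}\norm{h}^2
$$
for every $h$ supported on at most $cn$ elements of $S$.
\end{thm}

\section{Norms of all small submatrices}\label{sec:proofs}

Suppose that sparse vectors $x$ and $y$ make $\ip{Ax}{y}$ large, and that each has entries of a single magnitude. The vector with the larger support can then be located from a short random sample of the other. So few vectors admit such a description that none of them fits inside a random set. We use the randomness of whichever side has the larger support, which explains why both sides must be random.

In general, $x$ and $y$ spread their energy over an unbounded number of magnitudes, and we cannot afford a loss at each one. We first split both vectors into a part with a short description and a remainder, so that the remainders do not interact. Then we determine how a random set acts on all vectors with short descriptions.

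The sampling device is Maurey's empirical method \cite{Pis81}, which has been applied to restricted isometries, often at many scales, in \cite{RV08,Bou14,HR17}. The splitting is in the spirit of the weak regularity lemma \cite{FK99}.

\subsection{Reductions}\label{sec:reductions}

Fix $\delta\in(0,1/10]$, and define
$$
L=\lceil\delta^{-2}\rceil,\qquad\gamma=\frac{\eta}{10L},\qquad\beta=\frac{\gamma}{10},\qquad a=(1+\gamma)^{L-1}\le1+\frac{\eta}{5}.
$$
We choose a large number $\tau$, then a small number $c\le1/\tau$, and then a large number $N$, all depending only on $\delta,\eta,M$. Several estimates below hold only when a variable $t\ge\tau$ is large; each imposes a lower bound on $\tau$. We write $\alpha\approx\alpha'$ when $\abs{\alpha-\alpha'}\le\cnst\delta$.

The \emph{height} of an entry $x_i$ is $\sqrt n\abs{x_i}$. Put $\tau_j=\tau^{(1+\gamma)^j}$ for $j\ge0$. Given an \emph{offset} $\ell\in\{0,\dots,L-1\}$, define
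$$
u_{g-1}=\tau_{\ell+gL},\qquad t_g=\tau_{\ell+gL+1},\qquad\theta_g=t_g^{-\beta}\qquad\text{for $g=0,1,2,\dots$.}
$$
Thus $t_g=u_{g-1}^{1+\gamma}$ and $u_g=t_g^a$. These numbers divide the heights into the \emph{floor} $[0,u_{-1}]$, the \emph{gaps} $(u_{g-1},t_g]$, and the \emph{bands} $(t_g,u_g]$. For large $\tau$, we have $\theta_{g+1}\le\theta_g/2$ and $\sum_g\theta_g\le\delta$.

Different offsets have disjoint gaps. Given two vectors in the unit ball, we can therefore choose an offset for which the entries of each vector in the gaps have norm at most $2\delta$. We call such an offset \emph{good}. Write $x^\circ$ for the part of $x$ whose heights lie in the bands. If $x$ has at most $cn$ nonzero entries, its floor has norm at most $\sqrt c\,\tau_L\le\delta$. For such a vector and a good offset,
\begin{equation}\label{eq:bandpart}
\norm{x-x^\circ}\le3\delta.
\end{equation}

The gaps make different bands almost orthogonal. Say that $v$ has \emph{grade $g$} when
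$$
\norm{v}_\infty\le\frac{2u_g}{\theta_g^2\sqrt n}\qquad\text{and}\qquad\norm{v}_1\le\frac{6\sqrt n}{\theta_gt_g}.
$$
Suppose that $v$ has grade $g$ and $v'$ has grade $h>g$. Since $u_g/t_h\le t_h^{-\gamma/(1+\gamma)}\le\theta_h^9$,
\begin{equation}\label{eq:separation}
\sum\nolimits_i\abs{v_i}\abs{v'_i}\le\frac{12u_g}{\theta_g^2\theta_ht_h}\le12\theta_h^6\le\theta_g\theta_h.
\end{equation}
In the same way, if all heights of $f$ lie in the floor and $v_h$ has grade $h$ for each $h$, then
\begin{equation}\label{eq:floor-sep}
\abs{\ip{f}{\textstyle\sum_hv_h}}\le\sum\nolimits_h\theta_h\le\delta.
\end{equation}

\subsection{Structured vectors}

The next result handles one band. It removes from $x$ a vector with a short description, after which $x$ no longer correlates with the image of a given sparse vector. The proof is in Appendix~\ref{app:band}.

\begin{prop}\label{prop:band}
Let $B$ be $M$-flat, let $t\ge\tau$, and put $u=t^a$ and $\theta=t^{-\beta}$. There is a finite set $\W(B,t)\subset\C^n$, containing zero, with the following properties.
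\begin{enumerate}
\item We have $\log\abs{\W(B,t)}\le n/(\theta^{10}t^4)$, and $\W(B,t)=\{0\}$ when $\theta^3t^2\ge M\sqrt n$.
\item Each $w\in\W(B,t)$ satisfies $\norm{w}\le1$, $\abs{\supp w}\le17n/(\theta t)^2$, and $\norm{w}_\infty\le u/(\theta^2\sqrt n)$.
\item Suppose that $\norm{x}\le1$ and that the nonzero entries of $x$ have heights in $(t,u]$. Suppose that $\norm{v}\le2$ and $\norm{v}_1\le\sqrt n/(\theta^2t)$. Then some $w\in\W(B,t)$ satisfies
$$
\norm{w}\le\norm{x},\qquad\abs{\ip{x-w}{w}}\le\theta,\qquad\abs{\ip{x-w}{Bv}}\le22\theta.
$$
\end{enumerate}
\end{prop}

In part (3), we have $\norm{x}_1\le\sqrt n/t$ and $\norm{w}_1\le5\sqrt n/(\theta t)$. When $t=t_g$, the vectors $x$, $w$, and $x-w$ all have grade $g$.

For a given offset, we call a vector \emph{$B$-structured} if it has the form
$$
w=\sum\nolimits_gw_g\qquad\text{where}\qquad w_g\in\W(B,t_g)\quad\text{and}\quad\sum\nolimits_g\norm{w_g}^2\le1.
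$$
Such a vector has at most $n/\tau$ nonzero entries, and $\norm{w}^2\le1+\delta^2$ by \eqref{eq:separation}.

\begin{lemma}[Regularity]\label{lem:regularity}
Let $A$ be $M$-flat, and fix an offset. Let $x$ and $y$ be vectors in the unit ball whose nonzero entries have heights in the bands. There are an $A^*$-structured vector $w$ and an $A$-structured vector $z$ such that
$$
\ip{x-w}{w}\approx0,\qquad\ip{y-z}{z}\approx0,\qquad\ip{A(x-w)}{y-z}\approx0.
$$
\end{lemma}

\begin{proof}
Let $x_g$ and $y_g$ be the parts in band $g$. They vanish when $t_g>\sqrt n$, and there we take $w_g=z_g=0$. We construct the remaining vectors in decreasing order of $g$, writing $x'_g=x_g-w_g$ and $y'_g=y_g-z_g$.

First, apply Proposition~\ref{prop:band} to $y_g$ with $B=A$ and $v=\sum_{h>g}x'_h$ to obtain $z_g$. Second, apply it to $x_g$ with $B=A^*$ and $v=\sum_{h\ge g}y'_h$ to obtain $w_g$. We must check the hypotheses on $v$. In both cases,
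$$
\norm{v}_1\le\sum\nolimits_{h\ge g}\frac{6\sqrt n}{\theta_ht_h}\le\frac{12\sqrt n}{\theta_gt_g}\le\frac{\sqrt n}{\theta_g^2t_g}.
$$
Moreover, $\norm{x'_h}^2\le\norm{x_h}^2+2\theta_h$, and likewise for $y'_h$. So \eqref{eq:separation} gives $\norm{v}^2\le1+2\delta+\delta^2\le4$.

Put $w=\sum w_g$ and $z=\sum z_g$. The first two conclusions follow by summing the bounds $\abs{\ip{x'_g}{w_g}}\le\theta_g$ and $\abs{\ip{y'_g}{z_g}}\le\theta_g$, with \eqref{eq:separation} for the cross terms. For the third, note that
$$
\ip{A(x-w)}{y-z}=\sum\nolimits_g\ip{A\textstyle\sum_{h>g}x'_h}{y'_g}+\sum\nolimits_g\ip{x'_g}{A^*\textstyle\sum_{h\ge g}y'_h}.
$$
The two terms with index $g$ have modulus at most $22\theta_g$ each.
\end{proof}

\subsection{Random restrictions}

A random set takes its expected share of the energy of every structured vector. In addition, the fluctuation it creates has a transform that no sparse vector can detect.

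We need Talagrand's inequality \cite[Thm.~4.1.1]{Tal95} in the following form. Suppose that $\xi\in\R^n$ has independent coordinates, each confined to an interval of length one. For each closed convex set $\mathcal C$ and each $s>0$,
\begin{equation}\label{eq:talagrand}
\Prob{\xi\in\mathcal C}\cdot\Prob{\dist(\xi,\mathcal C)>s}\le\mathrm{e}^{-s^2/4}.
\end{equation}
All distances in this paper are Euclidean.

\begin{lemma}[Structured vectors]\label{lem:restriction}
Let $B$ be $M$-flat, let $S$ be a random set of density $p$, and put $\xi=\mathbf 1_S-p$. Except with probability $\exp\{-n^{1/2-2\eta/3}\}$, the following statements hold for every offset and every $B$-structured vector $w$.
\begin{gather}
\bigl\lvert\norm{w_S}^2-p\norm{w}^2\bigr\rvert\le2\delta.\label{eq:energy}\\
\abs{\ip{B^*(\xi\circ w)}{v}}\le5\delta\norm{v}\qquad\text{whenever $\abs{\supp v}\le2n/\tau$.}\label{eq:spread}
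\end{gather}
\end{lemma}

\begin{proof}
Fix an offset, and abbreviate $\W_g=\W(B,t_g)$. Call $g$ \emph{active} if $\theta_g^3t_g^2<M\sqrt n$. The active indices form an initial segment $0,\dots,G$, and $\W_g=\{0\}$ for $g>G$. For active $g$, define $m_g=\theta_g^6n/u_g^2$, so that $\norm{w_g}_\infty^2\le\theta_g^2/m_g$ on $\W_g$. We have
\begin{equation}\label{eq:budget}
\log\abs{\W_g}\le m_g,\qquad\sum_{h>g}\Bigl(\log\abs{\W_h}+\frac{17n}{(\theta_ht_h)^2}\Bigr)\le m_g,\qquad m_g\ge n^{1/2-\eta/2}.
\end{equation}
The first bound holds because $2a\le4-16\beta$. In the second, the sum is at most $36nt_{g+1}^{-2+2\beta}\le36nu_g^{-2-17\beta}$, whereas $m_g\ge nu_g^{-2-6\beta}$. For the third, we use $t_g^{2-3\beta}<M\sqrt n$ and $(2a+6\beta)/(2-3\beta)\le1+\eta/4$ to get $m_g\ge M^{-2}n^{1/2-\eta/8}$.

\emph{The energy.} For fixed $w_g\in\W_g$, Hoeffding's inequality shows that $\abs{\sum_i\xi_i\abs{w_{g,i}}^2}\le\theta_g$, except with probability $2\mathrm{e}^{-2m_g}$. The same bound holds on all of $\W_g$, except with probability $2\mathrm{e}^{-m_g}$. Sum over $g$, and use \eqref{eq:separation} for the cross terms, to reach \eqref{eq:energy}.

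\emph{The fluctuation.} We will show that $B^*(\xi\circ w)$ is close to a small $\ell_4$ ball. Let $K(\varrho)$ denote the $\ell_4$ ball of radius $\varrho$, and define
$$
Y_g=B^*\Bigl(\xi\circ\sum\nolimits_{h\ge g}w_h\Bigr),\qquad\varrho_{G+1}=0,\qquad\varrho_g^2=(1+\theta_g)\Bigl(\varrho_{g+1}^2+\frac{7M^2\norm{w_g}^2}{\sqrt n}\Bigr).
$$
We claim that, except with probability $\mathrm{e}^{-m_g}$, every choice of $(w_h)_{h\ge g}$ satisfies
\begin{equation}\label{eq:step}
\dist(Y_g,K(\varrho_g))\le\dist(Y_{g+1},K(\varrho_{g+1}))+4\theta_g.
\end{equation}

A \emph{history} consists of a choice of $(w_h)_{h>g}$ and a possible pattern for $\xi$ on their supports. By \eqref{eq:budget}, there are at most $\mathrm{e}^{m_g}$ histories. Fix a history and a vector $w_g\in\W_g$. The history specifies values for $Y_{g+1}$ and $\varrho_{g+1}$. Let $V$ be the point of $K(\varrho_{g+1})$ nearest to that value of $Y_{g+1}$. Then
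$$
\mathcal C=\{\zeta\in\R^n:\norm{V+B^*(\zeta\circ w_g)}_4\le\varrho_g\}
$$
is a deterministic closed convex set. We do not condition on the pattern.

Each coordinate of $Z=B^*(\xi\circ w_g)$ is a sum of independent centered terms. Expanding the fourth power gives $\E\abs{Z_j}^4\le\sigma^4$, where $\sigma^2=\sqrt3M^2\norm{w_g}^2/n$. Since $\E Z_j=0$,
$$
\E\abs{V_j+Z_j}^4\le\abs{V_j}^4+6\abs{V_j}^2\sigma^2+4\abs{V_j}\sigma^3+\sigma^4\le\bigl(\abs{V_j}^2+4\sigma^2\bigr)^2.
$$
Sum over $j$, and apply the triangle inequality in $\ell_2$:
$$
\E\norm{V+Z}_4^4\le\bigl(\norm{V}_4^2+4\sigma^2\sqrt n\bigr)^2\le(1+\theta_g)^{-2}\varrho_g^4.
$$
By Markov's inequality, $\Prob{\xi\in\mathcal C}\ge1-(1+\theta_g)^{-2}\ge\theta_g$. According to \eqref{eq:talagrand}, except with probability $\theta_g^{-1}\mathrm{e}^{-4m_g}$, there is a point $\zeta\in\mathcal C$ with $\norm{\xi-\zeta}\le4\sqrt{m_g}$. In this event,
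$$
\dist(V+Z,K(\varrho_g))\le\norm{B^*((\xi-\zeta)\circ w_g)}\le4\sqrt{m_g}\,\norm{w_g}_\infty\le4\theta_g.
$$
Take a union bound over the histories and the vectors $w_g$. The total failure probability is at most $\theta_g^{-1}\mathrm{e}^{-2m_g}\le\mathrm{e}^{-m_g}$ for large $n$. Applying the last display to the history that actually occurs, we obtain \eqref{eq:step}.

For a structured vector, $\varrho_0^2\le7\mathrm{e}^{\delta}M^2/\sqrt n\le9M^2/\sqrt n$. Iteration of \eqref{eq:step} places $B^*(\xi\circ w)$ within distance $4\delta$ of $K(3Mn^{-1/4})$. If $\abs{\supp v}\le2n/\tau$, H\"older's inequality yields
$$
\abs{\ip{B^*(\xi\circ w)}{v}}\le\bigl(4\delta+3M(2/\tau)^{1/4}\bigr)\norm{v}\le5\delta\norm{v}.
$$
There are $O(\log n)$ active bands over all offsets, so the last bound in \eqref{eq:budget} gives the stated probability.
\end{proof}

The floor is simpler because its entries are bounded. For a given offset, put $u=u_{-1}$. Let $\psi(s)$ equal $s^2$ on $[0,u/\sqrt n]$, decrease linearly to zero on $[u/\sqrt n,2u/\sqrt n]$, and vanish afterward. Then $0\le\psi(s)\le\min\{s^2,u^2/n\}$, and $\psi$ has Lipschitz constant $2u/\sqrt n$. Since $t_0\ge2u$, it vanishes on entries whose heights lie in the bands.

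\begin{lemma}[The floor]\label{lem:floor}
Let $\norm{A}\le1$, let $S$ be a random set of density $p$, and put $\xi=\mathbf 1_S-p$. Except with probability $2L\exp\{-\delta^2n/\tau_L^4\}$, for every offset and every $x$ in the unit ball with $\abs{\supp x}\le cn$,
$$
\Bigl\lvert\sum\nolimits_i\xi_i\,\psi(\abs{(Ax)_i})\Bigr\rvert\le3\delta.
$$
\end{lemma}

\begin{proof}
For fixed $x$, Hoeffding's inequality bounds the sum by $\delta$, except with probability $2\exp\{-2\delta^2n/u^4\}$. As a function of $x$, the sum has Lipschitz constant $2u$. The vectors in question have a $(\delta/u)$-net of cardinality at most $(\mathrm{e}/c)^{cn}(3u/\delta)^{2cn}$, which is less than $\exp\{\delta^2n/u^4\}$ when $c$ is small. Take a union bound over the net and the offsets.
\end{proof}

Each proof below invokes Lemmas~\ref{lem:restriction} and~\ref{lem:floor} a bounded number of times, and each invocation involves only one random set. Hence the joint distribution of the sets is irrelevant. For large $n$, all of these events occur except with probability $\exp\{-n^{1/2-\eta}\}$, and we assume that they do.

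\subsection{Proof of Theorem \ref{thm:main}: one small set}

By passing to the adjoint, we may assume that $T$ is the small set. Let $x$ be a unit vector supported on $T$, and put $Y=Ax$. Write $R=\Omega_0^c$, which is a random set of density $r=1-q$, and put $\xi=\mathbf 1_R-r$. We will bound the energy of $Y$ on $R$ from below.

Choose a good offset for $x$ and $Y$. Let $f$ be the floor of $Y$, and let $y=Y^\circ$, so that $\norm{Y-f-y}\le2\delta$. Apply Lemma~\ref{lem:regularity} to $x^\circ$ and $y$ to obtain $w$ and $z$. Put $y'=y-z$. Then
\begin{equation}\label{eq:pythagoras}
\norm{Y}^2\approx\norm{f}^2+\norm{z}^2+\norm{y'}^2.
\end{equation}

First, the structured part of $x$ is not too large. Since $x^\circ$ is supported on $T_0$,
$$
\norm{w}^2\approx\ip{x^\circ}{w}=\ip{x^\circ}{w_{T_0}}.
$$
By the Cauchy--Schwarz inequality and \eqref{eq:energy}, we have $\norm{w}^4\le p\norm{w}^2+\cnst\delta$. Thus $\norm{w}^2\le p+\cnst\sqrt\delta$.

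Second, only $w$ can produce the unstructured part of $Y$. Using \eqref{eq:floor-sep}, \eqref{eq:bandpart}, and Lemma~\ref{lem:regularity},
$$
\norm{y'}^2\approx\ip{y}{y'}\approx\ip{Y}{y'}\approx\ip{Ax^\circ}{y'}\approx\ip{Aw}{y'}.
$$
The last term has modulus at most $(\norm{w}^2+\norm{y'}^2)/2$. It follows that
\begin{equation}\label{eq:unstructured}
\norm{y'}^2\le p+\cnst\sqrt\delta.
\end{equation}

Third, the set $R$ collects its share of the structured part of $Y$. By \eqref{eq:floor-sep} and \eqref{eq:spread},
$$
\ip{y}{\xi\circ z}\approx\ip{Y}{\xi\circ z}=\ip{x}{A^*(\xi\circ z)}\approx0.
$$
Hence $\ip{y}{z_R}\approx r\ip{y}{z}\approx r\norm{z}^2$. We also have $\norm{z_R}^2\approx r\norm{z}^2$ by \eqref{eq:energy}. Therefore,
$$
\norm{y_R}^2\ge2\re\ip{y}{z_R}-\norm{z_R}^2\ge r\norm{z}^2-\cnst\delta.
$$

Last, Lemma~\ref{lem:floor} accounts for the floor:
$$
\norm{Y_R}^2\ge\norm{y_R}^2+\sum\nolimits_{i\in R}\psi(\abs{Y_i})\ge r\norm{z}^2+r\norm{f}^2-\cnst\delta.
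$$
Combine this bound with \eqref{eq:pythagoras} and \eqref{eq:unstructured} to get $\norm{Y_R}^2\ge r(\norm{Y}^2-p)-\cnst\sqrt\delta$. Since $\norm{Y}\le1$,
$$
\norm{Y_{\Omega_0}}^2\le q\norm{Y}^2+(1-q)p+\cnst\sqrt\delta\le p+q-pq+\cnst\sqrt\delta.
$$
A small enough choice of $\delta$ gives \eqref{eq:one}.

\subsection{Proof of Theorem \ref{thm:main}: two small sets}

Add independent random indices to $T_0$ and $\Omega_0$ until both have density $\max\{p,q,\delta^{1/4}\}$. This can only increase the maximum that we want to bound. We rename the common density $p$. In this subsection, $\approx$ allows an error of $\cnst\delta/p^2\le\cnst\sqrt\delta$.

Let $x$ and $y$ be unit vectors supported on $T$ and $\Omega$. Choose a good offset, and apply Lemma~\ref{lem:regularity} to $x^\circ$ and $y^\circ$. Define
$$
\tilde w=p^{-1}(\mathbf 1_{T_0}-p)\circ w,\qquad x''=x^\circ-w-\tilde w=x^\circ-p^{-1}w_{T_0}.
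$$
Define $\tilde z$ and $y''$ from $z$, $y^\circ$, and $\Omega_0$ in the same way. All of these vectors have norm at most $\cnst/p$, and the supports on each side lie in a set of cardinality at most $2n/\tau$. According to \eqref{eq:spread}, any term involving $\tilde w$ or $\tilde z$ may be dropped from the bilinear form. So
$$
\ip{Ax''}{y''}\approx\ip{A(x^\circ-w)}{y^\circ-z}\approx0\qquad\text{and}\qquad\ip{Ax}{y}\approx\alpha_1+\alpha_2,
$$
where $\alpha_1=\ip{Aw}{z}$ and $\alpha_2=\ip{Aw}{y''}+\ip{Ax''}{z}$.

Recall that $\ip{x^\circ}{w_{T_0}}=\ip{x^\circ}{w}\approx\norm{w}^2$ and $\norm{w_{T_0}}^2\approx p\norm{w}^2$, each with error at most $\cnst\delta$. Direct expansion gives
$$
\norm{x''}^2\approx\norm{x^\circ}^2-p^{-1}\norm{w}^2\qquad\text{and}\qquad p^{-1/2}\ip{x''}{w}\approx0.
$$
Thus both vectors $x_\pm=x''\pm p^{-1/2}w$ have squared norm at most $1+\cnst\sqrt\delta$. The same is true of $y_\pm=y''\pm p^{-1/2}z$. Because $\norm{A}\le1$, the two numbers
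$$
\kappa_\pm=\frac{\alpha_1}{p}\pm\frac{\alpha_2}{\sqrt p}\approx\ip{Ax_\pm}{y_\pm}
$$
have modulus at most $1+\cnst\sqrt\delta$. Finally,
$$
\alpha_1+\alpha_2=\sqrt p\,\Bigl(\frac{1+\sqrt p}{2}\,\kappa_+-\frac{1-\sqrt p}{2}\,\kappa_-\Bigr).
$$
We conclude that $\abs{\ip{Ax}{y}}\le\sqrt p+\cnst\sqrt\delta$. In terms of the original densities, $\norm{A_{\Omega T}}^2\le\max\{p,q\}+\cnst\delta^{1/4}$, which gives \eqref{eq:two}. \qed

\subsection{Proof of Corollary \ref{cor:kashin}}

Put $\sigma^2=(1-p)(1-q)/4$, and apply \eqref{eq:one} with $\eps=3\sigma^2$. Since $U$ is unitary, $\norm{(Ux)_R}\ge\sigma\norm{x}$ for every $x$ supported on $k=\lfloor cn\rfloor$ elements of $T_0$. Given $f$ supported on $T_0$, let $x$ consist of its $k$ largest entries. Then
$$
\norm{f-x}\le k^{-1/2}\norm{f}_1\qquad\text{and}\qquad\sigma\norm{x}\le\norm{(Uf)_R}+\norm{f-x}.
$$
These two bounds give \eqref{eq:robust}. The subspace $E$ is cut out of $\C^{T_0}$ by $n-\abs{\Omega_0}$ equations, and the last term of \eqref{eq:robust} vanishes there. The statement about $Uf$ follows when we interchange the two sides. \qed

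To verify \eqref{eq:recovery}, put $h=\hat x-x$. Minimality gives $\norm{h}_1\le2\sqrt{\abs{S}}\,\norm{h}+2\norm{x_{S^c}}_1$, and feasibility gives $\norm{(Uh)_R}\le2\nu$. Insert both bounds into \eqref{eq:robust}, and rearrange.

\subsection{Proof of Theorem \ref{thm:frames}}

The upper bound is the identity $\norm{\Phi}^2=n/d$. For the lower bound, put $\lambda=d/n$. The matrix $P=\lambda\Phi^*\Phi$ is an orthogonal projector with constant diagonal $\lambda$. Therefore $A=\lambda I-P$ is Hermitian and $M$-flat.

Let $h$ be a unit vector supported on at most $cn$ elements of $S$. Choose a good offset, and apply Lemma~\ref{lem:regularity} with $x=y=h^\circ$. Put $\xi=\mathbf 1_S-p$, which equals $1-p$ on the support of $h$. For $v\in\{w,z\}$, the bound \eqref{eq:spread} yields
$$
\lambda(1-p)\norm{v}^2\approx\lambda\ip{h}{\xi\circ v}=\ip{h}{A(\xi\circ v)}+\ip{Ph}{\xi\circ v}\approx\ip{Ph}{\xi\circ v}.
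$$
The right-hand side has modulus at most $\norm{Ph}\norm{v}$. Hence
$$
\norm{v}\le\frac{\norm{Ph}}{\lambda(1-p)}+\cnst\sqrt{\frac{\delta}{\lambda(1-p)}}.
$$
On the other hand, $\ip{Ah}{h}\approx\ip{Aw}{h^\circ}+\ip{A(h^\circ-w)}{z}$ and $\norm{h^\circ-w}\le1+\cnst\delta$. So
$$
\lambda-\norm{Ph}\le\abs{\ip{Ah}{h}}\le\norm{w}+\norm{z}+\cnst\delta.
$$
When $\delta$ is small in terms of $\lambda_0$ and $p$, these estimates force $\norm{Ph}\ge\lambda^2(1-p)/4$. To finish, note that $\norm{\Phi h}^2=\norm{Ph}^2/\lambda$. \qed

\section{Extremal Examples}\label{sec:examples}

This section proves Theorem~\ref{thm:sharp}. The extremal vectors are pulses whose support has been thinned by one of the random sets.

Fix a small number $\kappa>0$. Let $I$ be a block of $K$ consecutive indices, where $K$ does not depend on $n$. Put $g=K^{-1/2}\mathbf 1_I$ and $f=\DFT^*g$. Writing $\abs{j}$ for the cyclic distance from $j$ to zero, we have
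$$
\abs{f_j}^2\le\min\Bigl\{\frac Kn,\ \frac{n}{4K\abs{j}^2}\Bigr\}.
$$
Let $J=\{j:\abs{j}\le cn/3\}$ and $h=f_J$. If $K$ is large in terms of $c$ and $\kappa$, then $\norm{f-h}\le\kappa$.

With probability tending to one, $\Omega_0$ contains such a block $I$, and its complement $R$ has cardinality at most $(1-q+\kappa)n$. Condition on $\Omega_0$. Put $T'=T_0\cap J$ and $\xi=\mathbf 1_{T_0}-p$, and consider
$$
x=h_{T_0}=ph+\xi\circ h.
$$
The variance of $\norm{x}^2$ is at most $K/n$. With probability tending to one, $\norm{x}^2\ge p-2\kappa$. Since $\ip{\DFT x}{g}=\ip{x}{f}=\norm{x}^2$, we obtain
$$
\norm{\DFT_{IT'}}^2\ge\norm{x}^2\ge p-2\kappa.
$$
Interchanging the two sides gives a pair of small sets with the bound $q-2\kappa$. This proves the first assertion.

For the second assertion, observe that $\DFT f$ vanishes on $R$, so $\norm{(\DFT h)_R}\le\kappa$. The fluctuation satisfies
$$
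\E\norm{(\DFT(\xi\circ h))_R}^2=p(1-p)\norm{h}^2\,\frac{\abs{R}}{n}\le p(1-p)(1-q+\kappa).
$$
The norm inside this expectation is a convex function of $\xi$ with Lipschitz constant $\sqrt{K/n}$. By \eqref{eq:talagrand}, its variance tends to zero. With probability tending to one, we therefore have
$$
\norm{(\DFT x)_R}^2\le p(1-p)(1-q)+\cnst\kappa.
$$
Divide by $\norm{x}^2$, and use the fact that $\DFT$ is unitary. For small $\kappa$,
$$
\norm{\DFT_{\Omega_0T'}}^2\ge1-(1-p)(1-q)-\cnst\kappa/p\ge p+q-pq-\eps.\qed
$$

\section{Further Research Directions}\label{sec:future}

Several questions remain open.

\begin{enumerate}
\item Our theorems concern fixed densities, and the proof gives a very small value of $c$. Suppose that the number $m$ of rows in the submatrix $\DFT_{RT_0}$ is much smaller than the number $\abs{T_0}$ of columns. When does the lower bound of Corollary~\ref{cor:kashin} persist, after normalization, at the Gaussian sparsity $m/\log(\abs{T_0}/m)$?

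\item The Dirac comb suggests that the failure probability in Theorem~\ref{thm:main} is $\exp\{-c\sqrt n\}$. The loss of $\eta$ comes from the width of the bands and the tolerances $\theta_g$.

\item The random sets enter only through Lemmas~\ref{lem:restriction} and~\ref{lem:floor}. Explicit sets with the same properties would give an explicit Kashin subspace. For prime $n$, sets defined by power residues are natural candidates.
\end{enumerate}

\appendix

\section{Approximation in One Band}\label{app:band}

We now prove Proposition~\ref{prop:band}. The idea is to replace $Bv$ by an empirical approximation, to keep the entries that are comparable with the band, and to project $x$ onto the result.

\begin{proof}[Proof of Proposition \ref{prop:band}]
Let $x$ and $v$ be as in part (3), and put $b=Bv$. Then $\norm{b}\le2$ and $\norm{x}_1\le\sqrt n/t$.

Suppose first that $\theta^3t^2\ge M\sqrt n$. Then $\norm{b}_\infty\le M/(\theta^2t)\le\theta t/\sqrt n$, so $\abs{\ip{x}{b}}\le\theta$. We may take $w=0$ and $\W(B,t)=\{0\}$. For the rest of the proof, assume that $\theta^3t^2<M\sqrt n$.

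\emph{Sampling.} Put $\Lambda=2\sqrt n/(\theta^2t)$. The real and imaginary parts of $v$ have total $\ell_1$ norm at most $\Lambda$. Hence $v$ is the mean of a random vector that takes values among $0$, $\pm\Lambda e_j$, and $\pm\mathrm{i}\Lambda e_j$, where $e_1,\dots,e_n$ are the spikes. Let $\hat v$ be the average of
$$
s=\lceil n/(\theta^9t^4)\rceil
$$
independent copies, and put $\hat b=B\hat v$. Each coordinate of $\hat b$ is an average of $s$ independent terms with modulus at most $2M/(\theta^2t)$. Hoeffding's inequality, applied to the real and imaginary parts, gives
$$
\Prob{\abs{\hat b_i-b_i}>\frac{\theta^2t}{\sqrt n}}\le4\exp\Bigl\{-\frac{s\theta^8t^4}{16M^2n}\Bigr\}\le4\exp\Bigl\{-\frac{t^\beta}{16M^2}\Bigr\}\le t^{-10}.
$$
Fix a realization for which the set $J$ of indices with $\abs{\hat b_i-b_i}>\theta^2t/\sqrt n$ has cardinality at most $nt^{-10}$.

\emph{Truncation.} Let $\varphi$ be the part of $\hat b$ with heights in $[\theta t,u/\theta]$. On $\supp\varphi\setminus J$, we have $\abs{\varphi_i}\le2\abs{b_i}$. Moreover, $\norm{\varphi_J}\le u/(\theta t^5)\le1$. It follows that
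$$
\abs{\supp\varphi}\le\frac{16n}{(\theta t)^2}+\abs{J}\le\frac{17n}{(\theta t)^2}\qquad\text{and}\qquad\norm{\varphi}\le5.
$$

\emph{Projection.} If $\norm{\varphi}<\theta$, put $w=0$. Otherwise, put $w=\alpha\varphi/\norm{\varphi}$, where $\alpha$ is obtained from $\ip{x}{\varphi}/\norm{\varphi}$ by rounding the real and imaginary parts toward zero to multiples of $\theta/2$. Write $x'=x-w$. In both cases,
$$
\norm{w}\le\norm{x},\qquad\norm{w}_\infty\le\frac{u}{\theta^2\sqrt n},\qquad\abs{\ip{x'}{w}}\le\theta,\qquad\abs{\ip{x'}{\varphi}}\le5\theta.
$$
We also have $\norm{x'}_\infty\le2u/(\theta^2\sqrt n)$ and $\norm{x'}_1\le6\sqrt n/(\theta t)$.

\emph{The error.} We bound $\abs{\ip{x'}{b-\varphi}}$ by splitting the indices into four classes.
\begin{itemize}
\item The set $J$ contributes at most $\norm{x'_J}(\norm{b}+\norm{\varphi_J})\le6u/(\theta^2t^5)\le\theta$.
\item The set $\supp\varphi\setminus J$ contributes at most $\norm{x'}_1\,\theta^2t/\sqrt n\le6\theta$.
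\item Outside $J$, where $\hat b_i$ has height below $\theta t$, we have $x'_i=x_i$ and $\abs{b_i}\le2\theta t/\sqrt n$. These indices contribute at most $2\theta$.
\item Outside $J$, where $\hat b_i$ has height above $u/\theta$, we have $x'_i=x_i$ and $\abs{x_i}\le u/\sqrt n\le2\theta\abs{b_i}$. These indices contribute at most $2\theta\norm{b}^2\le8\theta$.
\end{itemize}
Together with the bound on $\ip{x'}{\varphi}$, this gives $\abs{\ip{x'}{b}}\le22\theta$.

\emph{Counting.} Let $\W(B,t)$ consist of zero and all vectors $w$ that this construction produces as $x$ and $v$ vary. Parts (2) and (3) have been verified. Each $w$ is determined by $\hat v$ and $\alpha$. There are at most $25/\theta^2$ values of $\alpha$. Since $s\ge n/t^4$, the number of values of $\hat v$ is at most
$$
\binom{4n+s}{s}\le(14t^4)^s.
$$
The assumption $\theta^3t^2<M\sqrt n$ implies that $n/(\theta^9t^4)\ge1$, so $s\le2n/(\theta^9t^4)$. We conclude that
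$$
\log\abs{\W(B,t)}\le s\log(350t^5)\le\frac{n}{\theta^{10}t^4}.\qedhere
$$
\end{proof}

\begin{thebibliography}{CZJDL26}

\bibitem[BFMW13]{BFMW13} A.~S. Bandeira, M.~Fickus, D.~G. Mixon, and P.~Wong. The road to deterministic matrices with the restricted isometry property. \emph{J. Fourier Anal. Appl.}, 19:1123--1149, 2013.

\bibitem[BIK26a]{BIK26a} W.~Burstein, A.~Iosevich, and B.~Krause. Fourier ratio and restricted isometry via entropic descent. arXiv:2609.22568, 2026.

\bibitem[BIK26b]{BIK26b} W.~Burstein, A.~Iosevich, and B.~Krause. A hierarchical online-compression approach to proportional subsets of bounded orthonormal systems. arXiv:2610.39025, 2026.

\bibitem[Bou14]{Bou14} J.~Bourgain. An improved estimate in the restricted isometry problem. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2116, pages 65--70. Springer, 2014.

\bibitem[CT06]{CT06} E.~J. Cand\`es and T.~Tao. Near-optimal signal recovery from random projections: Universal encoding strategies? \emph{IEEE Trans. Inform. Theory}, 52:5406--5425, 2006.

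\bibitem[CZJDL26]{CZJDL26} Z.~Chen, Y.~Zhang, Y.~Ji, Z.~Dong, and W.~Liu. A linear sparsity guarantee on random supports for subsampled unitary matrices. arXiv:2612.01557, 2026.

\bibitem[DS89]{DS89} D.~L. Donoho and P.~B. Stark. Uncertainty principles and signal recovery. \emph{SIAM J. Appl. Math.}, 49:906--931, 1989.

\bibitem[EB02]{EB02} M.~Elad and A.~M. Bruckstein. A generalized uncertainty principle and sparse representation in pairs of bases. \emph{IEEE Trans. Inform. Theory}, 48:2558--2567, 2002.

\bibitem[Far11]{Far11} B.~Farrell. Limiting empirical singular value distribution of restrictions of discrete Fourier transform matrices. \emph{J. Fourier Anal. Appl.}, 17:733--753, 2011.

\bibitem[FK99]{FK99} A.~Frieze and R.~Kannan. Quick approximation to matrices and applications. \emph{Combinatorica}, 19:175--220, 1999.

\bibitem[GMPT08]{GMPT08} O.~Gu\'edon, S.~Mendelson, A.~Pajor, and N.~Tomczak-Jaegermann. Majorizing measures and proportional subsets of bounded orthonormal systems. \emph{Rev. Mat. Iberoam.}, 24:1075--1095, 2008.

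\bibitem[HR17]{HR17} I.~Haviv and O.~Regev. The restricted isometry property of subsampled Fourier matrices. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2169, pages 163--179. Springer, 2017.

\bibitem[Kas77]{Kas77} B.~S. Kashin. Diameters of some finite-dimensional sets and classes of smooth functions. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 41:334--351, 1977.

\bibitem[KT07]{KT07} B.~S. Kashin and V.~N. Temlyakov. A remark on compressed sensing. \emph{Math. Notes}, 82:748--755, 2007.

\bibitem[Pis81]{Pis81} G.~Pisier. Remarques sur un r\'esultat non publi\'e de B.~Maurey. \emph{S\'eminaire d'Analyse Fonctionnelle 1980--1981}, Exp.~V. \'Ecole Polytechnique, 1981.

\bibitem[RV08]{RV08} M.~Rudelson and R.~Vershynin. On sparse reconstruction from Fourier and Gaussian measurements. \emph{Comm. Pure Appl. Math.}, 61:1025--1045, 2008.

\bibitem[Tal95]{Tal95} M.~Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 81:73--205, 1995.

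\bibitem[Tal98]{Tal98} M.~Talagrand. Selecting a proportion of characters. \emph{Israel J. Math.}, 108:173--191, 1998.

\bibitem[Tao05]{Tao05} T.~Tao. An uncertainty principle for cyclic groups of prime order. \emph{Math. Res. Lett.}, 12:121--127, 2005.

\bibitem[Tro08]{Tro08} J.~A. Tropp. On the linear independence of spikes and sines. \emph{J. Fourier Anal. Appl.}, 14:838--858, 2008.

\end{thebibliography}

\end{document}
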